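\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\bX}{\overline{X}}
\newcommand{\bT}{\overline{T}}
\newcommand{\rar}{\longrightarrow}
\newcommand{\Lot}{\otimes^{\mathbb L}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{Co}[Th]{Corollary}
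\newtheorem*{ThAp}{Theorem A$'$}
\numberwithin{equation}{section}

\title{Finiteness properties for general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a finitely generated commutative ring. We prove that, for $n\ge \max(2k+1,k+\dim R+1)$, the group $\GL_n(R)$ is of type $\F_k$ if and only if $K_1(R),\dots,K_k(R)$ are finitely generated. In particular $\SL_n(\Z[t])$, and every universal lattice $\SL_n(\Z[t_1,\dots,t_d])$, is of type $\F_k$ once $n$ is large; this was known for $k\le 2$. The result also applies to noncommutative rings such as group rings of polycyclic groups.

The main step is an induction with affine groups and relative buildings for Volodin spaces of free rings, with arbitrary local coefficients.
\end{abstract}

\maketitle

\section{Introduction}

The finiteness properties of $\SL_n(R)$ are well understood when $R$ is a ring of $S$--integers in a global field, see \cite{BS,BKW}. For finitely generated rings of higher dimension, the positive results stop at finite generation and finite presentation \cite{Sus77,RS,KM}. Bux--Mohammadi--Wortman \cite{BMW} showed that $\SL_n(\Z[t])$ is not of type $\FP_{n-1}$, but to our knowledge it has remained open whether this group is of type $\F_3$ for even one $n\ge 2$. Our main result determines, for every $k$, the finitely generated commutative rings whose general linear groups of large rank are of type $\F_k$:

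\begin{Th}\label{thm:A}
Let $R$ be a finitely generated commutative ring, let $k\ge 1$, and suppose that
\[ n\ \ge\ \max(2k+1,\ k+\dim R+1). \]
Then the following are equivalent.
\begin{enumerate}
\item $\GL_n(R)$ is of type $\F_k$.
\item $\GL_n(R)$ is of type $\FP_k$.
\item The abelian groups $K_1(R),\dots,K_k(R)$ are finitely generated.
\end{enumerate}
\end{Th}

Here $\dim R$ is the Krull dimension. A group is of type $\F_k$ if it has a classifying space with finite $k$--skeleton, and of type $\FP_k$ if the trivial module $\Z$ has a projective resolution which is finitely generated in degrees at most $k$.

For $k\le 2$, the theorem follows from stability for $K_1$ and $K_2$ together with the finite presentations of Steinberg groups found by Rehmann--Soul\'e \cite{RS} and Krsti\'c--McCool \cite{KM}. The implication (2)$\Rightarrow$(3) is a direct consequence of homological stability. What is new is that (3) implies (1) for $k\ge 3$. One step of the proof resembles Quillen's stability argument for general linear groups of fields, as presented and extended by Sprehn--Wahl \cite{SW}.

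\subsection{Rings of finite type}

Even when $R$ is commutative, the proof passes through noncommutative rings, and it applies in the following generality. All rings are associative and unital.

\begin{Def}\label{def:finitetype}
A ring $R$ is {\em of finite type} if there is a simplicial ring $\Lambda_\bullet$ and a map of simplicial rings $\Lambda_\bullet\to R$ which is a weak equivalence, such that each $\Lambda_p$ is a free ring on finitely many generators.
\end{Def}

Such a ring is finitely presented, being the coequalizer of $\Lambda_1\rightrightarrows\Lambda_0$. Finitely generated commutative rings and integral group rings of virtually polycyclic groups are of finite type (Proposition~\ref{prop:resolution}). Let $\sr(R)$ denote the Bass stable rank, normalized so that fields have stable rank $1$, and let $\E_n(R)\le\GL_n(R)$ be the elementary subgroup. A commutative noetherian ring has $\sr(R)\le\dim R+1$ \cite{Bass64}, so Theorem~\ref{thm:A} is a special case of:

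\begin{ThAp}
Let $R$ be a ring of finite type, let $k\ge 1$, and suppose that $n\ge\max(2k+1,k+\sr(R))$. Then statements (1), (2) and (3) of Theorem~\ref{thm:A} are equivalent. When they hold, every group between $\E_n(R)$ and $\GL_n(R)$ is of type $\F_k$.
\end{ThAp}

\subsection{Polynomial rings and group rings}

Known finite generation results in $K$--theory turn this into unconditional statements.

\begin{Co}\label{cor:B}
Let $k\ge 1$ and $n\ge\max(2k+1,k+d+2)$.

\noindent
(1) Let $\mathcal O$ be a finite field or a ring of $S$--integers in a number field, and let $R=\mathcal O[t_1,\dots,t_c,t_{c+1}^{\pm1},\dots,t_d^{\pm1}]$. Then $\SL_n(R)$ and $\GL_n(R)$ are of type $\F_k$.

\noindent
(2) If $\pi$ is a poly-$\Z$ group of Hirsch length $d$, then $\GL_n(\Z\pi)$ is of type $\F_k$.
\end{Co}

For example, $\SL_n(\Z[t])$ and $\SL_n(\Z[t,t^{-1}])$ are of type $\F_3$ for $n\ge7$.

\subsection{Finiteness lengths}

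The {\em finiteness length} $\phi(G)$ is the supremum of those $k$ for which $G$ is of type $\F_k$. Let $\kappa(R)\in\{0,1,\dots,\infty\}$ be the supremum of those $k$ for which $K_1(R),\dots,K_k(R)$ are finitely generated.

\begin{Co}\label{cor:C}
(1) For every finitely generated commutative ring $R$,
\[ \lim_{n\to\infty}\phi(\GL_n(R))=\kappa(R). \]

\noindent
(2) For $d\ge1$ and $n\ge 2d+2$,
\[ \Big\lfloor\frac{n-1}{2}\Big\rfloor\ \le\ \phi\big(\SL_n(\Z[t_1,\dots,t_d])\big)\ \le\ n-2 . \]
\end{Co}

Bass's conjecture \cite{Bass73} predicts that regular finitely generated commutative rings have finitely generated $K$--groups. By (1), its positive degree part holds for $R$ exactly when $\phi(\GL_n(R))$ tends to infinity. The upper bound in (2) is that of \cite{BMW}. Thus the finiteness length of the universal lattices grows linearly in $n$. We do not determine its exact value; see Remark~\ref{rem:range}.

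\subsection{Volodin spaces}

Volodin's space $X_n(R)\subset B\GL_n(R)$ is the union of the classifying spaces of the unitriangular subgroups, for all orderings of the basis \cite{Vol}. By Suslin \cite{Sus81,Sus82}, the homotopy fiber of this inclusion has the $K$--groups of $R$ as its homotopy groups in a range. Theorem~A$'$ will follow from this and the next result, which assumes nothing about $K$--theory or stable rank.

\begin{Th}\label{thm:D}
If $R$ is a ring of finite type and $n\ge 2k+1$, then $X_n(R)$ is of type $\FP_k$ (see Definition~\ref{def:FP}).
\end{Th}

Note that the groups from which $X_n(R)$ is assembled are usually not even finitely generated. The advantage of $X_n(R)$ over $B\GL_n(R)$ is that it commutes with simplicial resolutions of $R$. (Volodin's construction is applied to simplicial rings in Goodwillie's work \cite{Goo}.) This reduces the theorem to free rings. For those, we show that in a range the whole space is accounted for by matrices with entries of degree at most one (Theorem~\ref{thm:free}).

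\subsection{Relative buildings and the inductive argument}

In Quillen's argument \cite[Sec~6]{SW}, linear groups are studied in parallel with affine groups, which act on relative Tits buildings. Induction leaves a single critical degree to consider. In that degree, the affine extensions contribute nothing new, and what remains is a group of coinvariants of a Steinberg module. The vanishing of these coinvariants gains one degree for each unit of rank. Relative Steinberg coinvariants have since been used to prove homological stability with constant coefficients over many rings \cite{KMP,BMS}.

When the Volodin space of a free ring is filtered by degrees, the filtration quotients are governed by graded affine groups and a version of the relative building. We prove a slope~1 acyclicity theorem for these (Theorem~\ref{thm:building}) by an induction of similar shape. Finiteness properties require arbitrary coefficient modules, and for these the coinvariants in the critical degree need not vanish. We show instead that they die as soon as one more basis vector is available. To do so we play different sections of an affine extension against each other. This step is modelled on Vogtmann's treatment of relative isotropic buildings, see \cite{Vog} and \cite[Sec~4.1]{SW}. In the lowest degree it amounts to shortening a matrix entry by the commutator formula $e_{ij}(ab)=[e_{im}(a),e_{mj}(b)]$, as one does when presenting Steinberg groups \cite{RS,KM}.

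\medskip

\noindent
{\em Organization of the paper:} Section~\ref{sec:volodin} introduces Volodin spaces and states the results that we use from the literature. Section~\ref{sec:building} proves the acyclicity theorem for relative buildings, and Section~\ref{sec:free} applies it to the Volodin space of a free ring. The results stated above are deduced in Section~\ref{sec:finiteness}. Appendix~\ref{app:pairs} contains two spectral sequence lemmas, and Appendix~\ref{app:resolution} constructs resolutions of noetherian rings.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Volodin spaces and $K$--theory}\label{sec:volodin}

In this section we describe Volodin spaces in terms of directed graphs, and record their relation to $K$--theory. We write $BG$ for the nerve of a group $G$, with $p$--simplices the tuples $(g_1,\dots,g_p)$. By a subcomplex we mean a simplicial subset.

\begin{Def}
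Let $S$ be a finite set, and let $s=(g_1,\dots,g_p)$ be a tuple of $S\times S$ matrices over a ring $R$, with all diagonal entries equal to $1$. The {\em graph} of $s$ has vertex set $S$, and an arrow $i\to j$ whenever $i\neq j$ and some $g_l$ has nonzero $(i,j)$ entry. The {\em Volodin space}
\[ X_S(R)\subset B\GL_S(R) \]
consists of the tuples whose graph has no oriented cycle. For such a tuple, $\tau(s)$ is the partial order on $S$ generated by the arrows. We write $X_n(R)$ when $S=\{1,\dots,n\}$.
\end{Def}

Paths are always oriented. We say that $j$ is {\em reached from} a subset $P\subset S$ if there is a path from an element of $P$ to $j$.

For a partial order $\tau$ on $S$, let $T^\tau(R)$ be the nilpotent group of matrices with ones on the diagonal whose $(i,j)$ entry, for $i\ne j$, vanishes unless $i<_\tau j$. Then $BT^\tau(R)$ consists of the simplices with $\tau(s)\subset\tau$. Hence
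\begin{equation}\label{equ:cover}
X_S(R)=\bigcup_\tau BT^\tau(R)\qquad\text{and}\qquad T^\tau(R)\cap T^{\tau'}(R)=T^{\tau\cap\tau'}(R).
\end{equation}
Moreover $\tau(t)\subset\tau(s)$ whenever the matrices of $t$ lie in the group generated by those of $s$, for instance when $t$ is a face of $s$.

Let $V_n(R)\to X_n(R)$ be the pull-back of the universal cover of $B\GL_n(R)$. Each component of $V_n(R)$ is a regular cover of $X_n(R)$, and the identity component has deck group $\E_n(R)$.

\begin{thm}[Suslin \cite{Sus81,Sus82}]\label{thm:suslin}
Let $R$ be a ring of finite stable rank, and let $i\ge1$.

\noindent
(1) If $n\ge i+\sr(R)$, then $\pi_{i-1}V_n(R)\cong K_i(R)$. For $i=1$ this is the theorem of Bass and Vaserstein that $\GL_n(R)\to K_1(R)$ is onto with kernel $\E_n(R)$.

\noindent
(2) If $n\ge\max(2i+1,i+\sr(R))$, then $H_i(\GL_n(R);\Z)\to H_i(\GL(R);\Z)$ is an isomorphism.
\end{thm}

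To pass from type $\FP_k$ to type $\F_k$, we use two facts about the Steinberg group $\St_n(R)$.

\begin{thm}\label{thm:steinberg}
(1) (van der Kallen \cite{vdK}, Suslin--Tulenbaev \cite{ST}) If $n\ge\sr(R)+2$, the kernel of $\St_n(R)\to\E_n(R)$ is isomorphic to $K_2(R)$.

\noindent
(2) (Krsti\'c--McCool \cite{KM}) If $R$ is a finitely presented ring and $n\ge4$, then $\St_n(R)$ is finitely presented.
\end{thm}

We will measure finiteness and acyclicity of spaces as follows.

\begin{Def}\label{def:FP}
(1) A space $Z$ is {\em of type $\FP_k$} if
\[ \colim_\alpha H^q(Z;M_\alpha)=0\qquad\text{for all } q\le k \]
whenever $(M_\alpha)$ is a directed system of local systems on $Z$ with colimit zero.

\noindent
(2) For a pair $(Z,Z')$, let $\nu(Z,Z')$ be the least $q$ such that $H_q(Z,Z';M)\neq0$ for some local system $M$ on $Z$, or $\infty$ if there is no such $q$.
\end{Def}

By the Bieri--Eckmann criterion \cite[Thm~1.3]{Bieri}, a group $G$ is of type $\FP_k$ if and only if $BG$ is. Note also that $H^q(Z,Z';M)=0$ for $q<\nu(Z,Z')$, since the relative chains of the universal cover form a complex of free modules which is exact in those degrees.

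\section{The relative buildings of a free ring}\label{sec:building}

In this section we define graded affine groups over a free ring, and pairs of spaces which stand in for their action on a relative building. We then prove that these pairs are highly acyclic.

Here and in Section~\ref{sec:free}, $A=\Z\langle x_1,\dots,x_d\rangle$ is a free ring. Let $A_r$ be the span of the words of length $r$, with $A_r=0$ for $r<0$. A {\em graded set} is a finite set $S$ with a function $h\colon S\to\Z$, called the {\em level}. An $S\times S$ matrix is {\em homogeneous} if its $(i,j)$ entry lies in $A_{h(j)-h(i)}$ for all $i,j$. Such matrices form a ring. Let
\[ \bX(S)\subset X_S(A)\qquad\text{and}\qquad \bT^\tau\le T^\tau(A) \]
be the subcomplex and the subgroup given by the homogeneous matrices. For a simplex of $\bX(S)$, the level weakly increases along arrows.

Fix a nonempty graded set $J$. We call $(P,N)$ {\em admissible} if $P$ and $N$ are disjoint graded sets, $J\subset N$, and
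\[ h(i)\le h(j)\ \text{ for } i\in P,\ j\in N,\qquad h(m)<h(j)\ \text{ for } m\in N\setminus J,\ j\in J. \]

\begin{Def}\label{def:building}
For $(P,N)$ admissible, let $Y(P,N)\subset\bX(P\sqcup N)$ be the subcomplex of simplices with no arrow ending in $P$. Its matrices have the block form
\[ \begin{bmatrix} I_P&u\\0&g\end{bmatrix}. \]
Let $\partial Y(P,N)$ be the subcomplex of simplices for which some element of $J$ is not reached from $P$. The {\em relative building} is the pair
\[ \TT(P,N)=\big(Y(P,N),\partial Y(P,N)\big). \]
\end{Def}

Both members of the pair are unions of nerves of groups. For a partial order $\rho$ on $N$, let $G_\rho$ be the group of matrices as above with $g\in\bT^\rho$. For a subset $D\subset N$ which is downward closed for $\rho$, let $G_{\rho,D}\le G_\rho$ be the subgroup where the columns of $u$ indexed by $D$ vanish. Then
\begin{equation}\label{equ:Ycover}
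Y(P,N)=\bigcup_\rho BG_\rho\qquad\text{and}\qquad\partial Y(P,N)=\bigcup_{\rho,\ D\cap J\neq\emptyset}BG_{\rho,D}.
\end{equation}

\begin{rem}
To explain the name, let $V$ be the free module on $P\sqcup N$ and $V_0$ the summand spanned by $P$. The matrices above belong to the affine group of automorphisms fixing $V_0$ pointwise. A simplex lies in $\partial Y(P,N)$ exactly when it preserves a coordinate summand $W$ with $W\cap V_0=0$ that contains a basis vector from $J$. So $\TT(P,J)$ is a Volodin analogue of the homotopy orbits of the affine group acting on the cone over the poset $\{W\neq0\mid W\cap V_0=0\}$, relative to its base; compare \cite[Sec~6.1]{SW}. The elements of $N\setminus J$ are spare indices, on which no condition is imposed.
\end{rem}

The main result of the section says that each spare index still raises the acyclicity by one.

\begin{thm}\label{thm:building}
For every admissible $(P,N)$, we have $\nu\,\TT(P,N)\ge|N|$.
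\end{thm}

The proof is by induction on $|N\setminus J|$. Section~\ref{sec:covers} provides the start of the induction, and Section~\ref{sec:critical} the induction step.

\subsection{A product decomposition}\label{sec:covers}

A {\em cover} in a partial order is a relation $i<j$ with no element strictly in between. The next lemma takes the place of the join decomposition of the relative building in \cite[Sec~3.1]{SW}.

\begin{lem}\label{lem:covers}
Let $Z'\subset Z\subset\bX(S)$ be subcomplexes such that membership of a simplex $s$ in each of them depends only on $\tau(s)$. If $\tau(s)$ has at least $c$ covers for every $s\in Z\setminus Z'$, then $\nu(Z,Z')\ge c$.
\end{lem}

\begin{proof}
If $s\in Z$ then $B\bT^{\tau(s)}\subset Z$, because any simplex of $B\bT^{\tau(s)}$ is a face of its concatenation with $s$. Filter the relative chain complex by the number of relations in $\tau(s)$. The associated graded is the sum, over the orders $\tau$ occurring in $Z\setminus Z'$, of the relative chains of
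\[ \Big(B\bT^\tau,\ \bigcup_{\tau'\subsetneq\tau}B\bT^{\tau'}\Big). \]
Reading off the entries at the covers of $\tau$ is a surjective homomorphism
\[ \bT^\tau\rar\prod_{\text{covers } i<j}A_{h(j)-h(i)}. \]
A simplex $s$ of $B\bT^\tau$ has $\tau(s)=\tau$ exactly when every cover is an arrow of $s$. So the pair above is the preimage of the product of the pairs $(BA_{h(j)-h(i)},*)$. All relative cells of this product have dimension at least $c$, and Lemma~\ref{lem:bundle}(1) applies.
\end{proof}

\subsection{Vanishing in the critical degree}\label{sec:critical}

We need to treat the relative buildings together with their affine extensions. If $(P\sqcup L,N)$ is admissible, let
\[ \TT(P,N;L) \]
be the preimage of the pair $\TT(P,N)$ under the map $Y(P\sqcup L,N)\to Y(P,N)$ which deletes the rows and columns indexed by $L$. This map is a restriction of the map of nerves induced by a surjection of affine groups, as in Lemma~\ref{lem:bundle}(1).

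Now let $(P,N)$ be admissible with $N\neq J$. Let $N_0$ be the set of elements of lowest level in $N$; it is disjoint from $J$. For a nonempty subset $L\subset N_0$, let $Y^L\subset Y(P,N)$ be the subcomplex of simplices having no arrow from $N$ to $L$, and set
\[ \TT^L=\big(Y^L,\ Y^L\cap\partial Y(P,N)\big). \]

\begin{lem}[Induction step]\label{lem:step}
Let $N'=N\setminus L$ and $e=|N'|$. Suppose that $\nu\,\TT(P',N')\ge e$ whenever $(P',N')$ is admissible. Then $\nu\,\TT^L\ge e+1$.
\end{lem}

\begin{proof}
With respect to the decomposition $P\sqcup L\sqcup N'$, the matrices occurring in $Y^L$ have the form
\begin{equation}\label{equ:blocks}
\begin{bmatrix}I&c&u\\0&I&v\\0&0&g\end{bmatrix}
=\begin{bmatrix}I&0&u\\0&I&v\\0&0&g\end{bmatrix}
\begin{bmatrix}I&c&0\\0&I&0\\0&0&I\end{bmatrix}.
\end{equation}
We abbreviate the two factors to $(u,v,g)$ and $c$. Conjugation by $c$ takes $(u,v,g)$ to $(u+cv,v,g)$. The subpair of $\TT^L$ where $c=0$ is $\TT(P,N';L)$. Let $M$ be a local system on $Y^L$, and let
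\[ \iota\colon H_e(\TT(P,N';L);M)\rar H_e(\TT^L;M) \]
be induced by the inclusion. The lemma follows from two statements:
\begin{enumerate}
\item[(I)] $H_q(\TT^L;M)=0$ for $q<e$, and $\iota$ is surjective;
\item[(II)] $\iota$ is zero.
\end{enumerate}

\smallskip

\noindent
{\em Proof of (I).} For a simplex $s$ of $Y^L$, let $L(s)\subset L$ be the set of elements receiving an arrow from $P$. This set can only shrink on passing to a face. Filter the chains of $\TT^L$ by $|L(s)|$. The associated graded is a sum of complexes $\mathcal C_{K}$ for $K\subset L$, where $\mathcal C_K$ is supported on the simplices with $L(s)=K$ for which all of $J$ is reached from $P$. The bottom step $\mathcal C_\emptyset$ is the chain complex of $\TT(P,N';L)$. It is therefore enough to show that $\mathcal C_K$ has no homology in degrees below $e+|K|$.

Let $C_K=\prod_{m\in K}C_{\{m\}}$ be the group of matrices $c$ supported in the columns $K$. Let $Z_K\subset BC_K$ be the subcomplex of simplices which are trivial in at least one factor. Then $(BC_K,Z_K)$ is the product of the pairs $(BC_{\{m\}},*)$, so $\nu(BC_K,Z_K)\ge|K|$. Next, consider the pair
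\[ (F,F')=\TT(P\sqcup K,N';L\setminus K). \]
It has $\nu(F,F')\ge e$ by the hypothesis and Lemma~\ref{lem:bundle}(1). Conjugation by $C_K$ adds multiples of the rows indexed by $K$ to the rows indexed by $P$. Hence, by \eqref{equ:Ycover}, both $F$ and $F'$ are unions of nerves of $C_K$--invariant groups.

In the notation of Lemma~\ref{lem:bundle}(2), the simplices with $L(s)\subset K$ form $F\rtimes C_K$, and those with $L(s)\subsetneq K$ form the preimage $p^{-1}Z_K$. When $L(s)=K$, an element of $J$ is reached from $P$ if and only if it is reached from $P\sqcup K$ using only the arrows of the factors $(u,v,g)$. Thus $\mathcal C_K$ is the chain complex of
\[ \big(F\rtimes C_K,\ (F'\rtimes C_K)\cup p^{-1}Z_K\big), \]
and Lemma~\ref{lem:bundle}(2) gives the required bound.

\smallskip

\noindent
{\em Proof of (II).} Fix $m\in L$. Let $\Omega$ be the finite set of pairs $(i,w)$ with $i\in P$ and $w$ a word of length $h(m)-h(i)$. For $j\in N'$ we have $h(i)\le h(m)\le h(j)$, and because $A$ is free,
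\[ A_{h(j)-h(i)}=\bigoplus_w w\cdot A_{h(j)-h(m)}. \]
So the $i$th row of $u$ can be written uniquely as
\[ u_i=\sum_w w\,u_{(i,w)}, \]
where each $u_{(i,w)}$ is a row whose $j$th entry lies in $A_{h(j)-h(m)}$. This decomposition is additive, and commutes with right multiplication by $g$.

For $\Theta\subset\Omega$, let $\TT_\Theta\subset\TT(P,N')$ be the subpair where $u_\omega=0$ for all $\omega\notin\Theta$. Regard $\Theta$ as a graded set concentrated in level $h(m)$. Using the $u_\omega$ as rows identifies $\TT_\Theta$ with $\TT(\Theta,N')$, so $\nu\,\TT_\Theta\ge e$ by hypothesis. Let $\widetilde\TT_\Theta\subset\TT(P,N';L)$ be the preimage of $\TT_\Theta$, and let $\mathcal H_\Theta$ be the image of $H_e(\widetilde\TT_\Theta;M)$ in $H_e(\TT^L;M)$. Then $\mathcal H_\Omega$ is the image of $\iota$. Also $\mathcal H_\emptyset=0$: the two members of $\widetilde\TT_\emptyset$ are equal, since $J$ is nonempty and no arrow leaves $P$. It thus suffices to show that
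\[ \mathcal H_\Theta\subset \mathcal H_{\Theta\setminus\{\omega\}}\qquad\text{for every }\omega=(i,w)\in\Theta. \]

Define $\sigma(u,g)=(u,v,g)$, where the $m$th row of $v$ is $u_\omega$ and its other rows are zero. The rows $u_\omega$ and $v_m$ obey the same rule under multiplication of matrices, so $\sigma$ is a homomorphism. It induces a section of $\widetilde\TT_\Theta\to\TT_\Theta$. By Lemma~\ref{lem:bundle}(1), every section is surjective on $H_e$. Hence $\mathcal H_\Theta$ is the image of the map on $H_e$ induced by $\sigma\colon\TT_\Theta\to\TT^L$.

Let $c$ have $(i,m)$ entry $-w$ and all other entries zero, and put $\sigma'=c\sigma c^{-1}$. Conjugation by $c$ subtracts $wu_\omega$ from $u_i$, so $\sigma'$ takes values in $\widetilde\TT_{\Theta\setminus\{\omega\}}$. We claim that the usual homotopy between the conjugate maps $\sigma$ and $\sigma'$ is a homotopy of maps of pairs $\TT_\Theta\to\TT^L$.

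Over a simplex $s$, this homotopy only involves matrices in the group generated by $\sigma(s)$ and $c$. Let $t$ be the tuple $\sigma(s)$ with $c$ appended. The graph of $t$ is that of $s$, together with the arrow $i\to m$ and some arrows $m\to j$ with $j\in N'$. In particular $t\in Y^L$. Whenever $m\to j$ is an arrow of $t$, the $j$th entry of $u_\omega$ is nonzero for some matrix of $s$, so $i\to j$ is an arrow of $s$. Therefore the same elements of $J$ are reached from $P$ in $t$ as in $s$. Every simplex of the homotopy over $s$ has its order contained in $\tau(t)$, and the claim follows.

Homotopic maps of pairs have the same image in homology, the coefficients on the source being pulled back from the target. So $\mathcal H_\Theta$ is also the image of the map induced by $\sigma'$, which lies in $\mathcal H_{\Theta\setminus\{\omega\}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:building}]
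We argue by induction on $|N\setminus J|$, for all $P$ at once. Suppose that $N=J$, and let $s$ be a simplex not in $\partial Y(P,N)$. No element of $N$ is minimal for $\tau(s)$, so each is the upper end of a cover, and Lemma~\ref{lem:covers} gives the result.

Suppose that $N\ne J$. An arrow from $N$ to $N_0$ must start in $N_0$, and the graph of a simplex has no cycles. So some element of $N_0$ receives no arrow from $N$. This shows that the subcomplexes $Y^{\{m\}}$ with $m\in N_0$ cover $Y(P,N)$. An intersection of $p+1$ of them is a subcomplex $Y^L$ with $|L|=p+1$, and Lemma~\ref{lem:step} gives $\nu\,\TT^L\ge|N|-p$. Now apply Lemma~\ref{lem:MV}.
\end{proof}

\section{The Volodin space of a free ring}\label{sec:free}

In this section we filter $X_n(A)$ by degrees, and estimate the filtration quotients using the relative buildings.

Let $s=(g_1,\dots,g_p)$ be a simplex of $X_n(A)$. The {\em weight} of an arrow $i\to j$ is the largest degree of the $(i,j)$ entry of a matrix $g_l$. The weight of a path is the sum of the weights of its arrows. The {\em depth} $a_s(j)\ge0$ is the largest weight of a path ending at $j$, the constant path included.

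By the formula for a product of matrices, each arrow of a face of $s$ can be replaced by a path of $s$ with the same endpoints and at least the same weight. So depths do not increase on passing to a face, and the simplices all of whose depths are at most $1$ form a subcomplex $X^1_n(A)$.

\begin{thm}\label{thm:free}
For every $n$, we have $\nu\big(X_n(A),X_n^1(A)\big)\ge n/2$.
\end{thm}

\subsection{Levels}

We attach to each simplex a grading of $\{1,\dots,n\}$. It is almost the depth, except that an index of depth $0$ is moved to level $1$ when possible, where it can serve as a spare index. Put $b_s(j)=\max(a_s(j),1)$ and
\[ I_s=\{\,i\mid \text{for some $j$, there is a path from $i$ to $j$ of weight } b_s(j)\,\}. \]
Elements of $I_s$ have depth $0$, as otherwise such a path could be extended backwards to one of weight greater than $a_s(j)$. Define
\[ h_s(j)=\begin{cases}0&\text{if } j\in I_s,\\ b_s(j)&\text{otherwise.}\end{cases} \]
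Then $b_s=\max(h_s,1)$ and $I_s=h_s^{-1}(0)$.

Conversely, fix a function $h\colon\{1,\dots,n\}\to\Z_{\ge0}$, and set
\begin{equation}\label{equ:INJ}
I=\{h=0\},\qquad N=\{h\ge1\},\qquad J=\{h\ge2\}.
\end{equation}
Let $X(h)\subset X_n(A)$ be the subcomplex of simplices in which every arrow $i\to j$ has weight at most $h(j)-h(i)$. Call an arrow {\em tight} if equality holds, and a path tight if all of its arrows are.

\begin{lem}\label{lem:strata}
A simplex $s$ of $X_n(A)$ has $h_s=h$ if and only if it lies in $X(h)$ and
\begin{enumerate}
\item[(a)] every element of $J$ is the end of a tight path starting in $I$;
\item[(b)] every element of $I$ is the start of a tight path ending in $N$.
\end{enumerate}
\end{lem}

\begin{proof}
We first check that $s\in X(h_s)$. Note that $a_s\le h_s$, and let $i\to j$ be an arrow of weight $r$. If $h_s(i)=a_s(i)$, then
\[ r\le a_s(j)-a_s(i)\le h_s(j)-h_s(i). \]
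Otherwise $i\notin I_s$ and $h_s(i)=1$. Then $j\notin I_s$, since an index with an arrow to $I_s$ belongs to $I_s$. Also $r\neq b_s(j)$, since $i\notin I_s$. Hence $r\le b_s(j)-1=h_s(j)-h_s(i)$.

Now let $s$ be any simplex of $X(h)$. A path from $i$ to $j$ has weight at most $h(j)-h(i)$, with equality exactly when it is tight. So $a_s\le h$, and $b_s=\max(h,1)$ if and only if (a) holds. In that case, a path from $i$ to $j$ has weight $b_s(j)$ exactly when it is tight, $i\in I$ and $j\in N$. Then $I_s=I$ if and only if (b) holds.
\end{proof}

Let $\bX(h)$ denote $\bX(S)$ for $S=\{1,\dots,n\}$ graded by $h$. It is a subcomplex of $X(h)$ in which all arrows are tight. Let $Z_a,Z_b\subset\bX(h)$ be the subcomplexes where (a), respectively (b), fails.

\begin{prop}\label{prop:strata}
If $J\ne\emptyset$, then $\nu\big(\bX(h),Z_a\cup Z_b\big)\ge\max(|I|,|N|)$.
\end{prop}

\begin{proof}
If $s\notin Z_b$, no element of $I$ is maximal for $\tau(s)$, so each is the lower end of a cover. The bound $|I|$ thus follows from Lemma~\ref{lem:covers}.

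For the bound $|N|$, let $\pi$ be a partial order on $I$, and let $I_0\subset I$ be upward closed for $\pi$. Let $W(\pi,I_0)\subset\bX(h)$ be the subcomplex of simplices whose arrows within $I$ are increasing for $\pi$, and which have no arrow from $I_0$ to $N$. There are no arrows from $N$ to $I$, so its matrices have the form
\[ \begin{bmatrix}t&u\\0&g\end{bmatrix}=\begin{bmatrix}1&u\\0&g\end{bmatrix}\begin{bmatrix}t&0\\0&1\end{bmatrix}, \]
with $t\in T^\pi(\Z)$ and with the rows of $u$ indexed by $I_0$ equal to zero. The first factors make up a copy of $Y(I\setminus I_0,N)$. The group $T^\pi(\Z)$ acts on them by $u\mapsto tu$. This keeps the rows in $I_0$ zero, because $I_0$ is upward closed, and it keeps zero columns zero. So it preserves each of the groups in \eqref{equ:Ycover}. Whether an element of $J$ is reached from $I$ does not depend on the arrows within $I$. Hence
\[ \big(W(\pi,I_0),\ W(\pi,I_0)\cap Z_a\big)=\TT(I\setminus I_0,N)\rtimes T^\pi(\Z). \]
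By Theorem~\ref{thm:building} and Lemma~\ref{lem:bundle}(2), this pair has $\nu\ge|N|$.

The family of these subcomplexes is closed under intersection:
\[ W(\pi,I_0)\cap W(\pi',I_0')=W(\pi\cap\pi',I_0\cup I_0'). \]
So by Lemma~\ref{lem:MV}, $\nu(W,W\cap Z_a)\ge|N|$ for every union $W$ of them. Now $\bX(h)$ is the union of all of them, and $Z_b$ is the union of those with $I_0\neq\emptyset$. Indeed, if (b) fails for $s$ at $i$, take $\pi=\tau(s)|_I$ and $I_0=\{i'\mid i'\ge_\pi i\}$; conversely, no path leaves $I_0$ in a simplex of $W(\pi,I_0)$. The bound follows from the exact sequence
\[ H_q(\bX(h),Z_a;M)\rar H_q(\bX(h),Z_a\cup Z_b;M)\rar H_{q-1}(Z_b,Z_b\cap Z_a;M). \qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:free}}

If $t$ is a face of $s$, then $b_t\le b_s$; and if $b_t=b_s$, then $I_t\subset I_s$. So the integer
\[ (n+1)\sum_j b_s(j)+|I_s| \]
does not increase on passing to a face, and it stays the same only if $h_s$ does. Use it to filter the chain complex of $(X_n(A),X^1_n(A))$, with coefficients in any local system. A simplex lies outside $X_n^1(A)$ exactly when $h_s$ takes a value at least $2$. By Lemma~\ref{lem:strata}, the associated graded is thus the sum, over all $h$ with $J\ne\emptyset$, of the chains of the pairs $(X(h),X'(h))$, where $X'(h)$ is the subcomplex on which (a) or (b) fails.

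Consider the ring of matrices whose $(i,j)$ entry has degree at most $h(j)-h(i)$, where $\deg 0=-\infty$. Keeping only the part of degree $h(j)-h(i)$ of each entry is a ring retraction onto the homogeneous matrices, and so gives a surjection on groups of units. Under the induced map of nerves, $X(h)$ is the full preimage of $\bX(h)$. Indeed, the diagonal entries are unchanged, and the discarded arrows strictly increase the level, so they cannot lie on a cycle. The arrows that are kept are precisely the tight ones, so $X'(h)$ is the preimage of $Z_a\cup Z_b$. By Lemma~\ref{lem:bundle}(1) and Proposition~\ref{prop:strata},
\[ \nu(X(h),X'(h))\ \ge\ \max(|I|,|N|)\ \ge\ n/2 . \]
The filtration is exhaustive and bounded below, so the theorem follows. \qed

\begin{rem}\label{rem:range}
The factor $2$ in our ranges comes from this last inequality only: Proposition~\ref{prop:strata} gives the maximum of its two bounds and not their sum. Our range is not optimal in every case, as $\SL_4(\Z[t])$ is finitely presented \cite{RS,KM}. We do not know whether $\SL_n(\Z[t])$ is of type $\F_{n-2}$ for all $n$.
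\end{rem}

\section{Finiteness properties}\label{sec:finiteness}

We now pass from free rings to rings of finite type, and then from Volodin spaces to groups.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Suppose first that $R=A$ is free on finitely many generators. The space $X^1_n(A)$ is the union of the $X(h)$ for $h\colon\{1,\dots,n\}\to\{0,1\}$, as every simplex $s$ lies in $X(a_s)$. So it is the union of the finitely many subcomplexes $X(h)\cap BT^\tau(A)$. Each of these is the nerve of a group of unitriangular matrices with entries in the finitely generated abelian group $A_0\oplus A_1$, and the same holds for their intersections. Such groups are finitely generated nilpotent, hence of type $\FP_\infty$. By the Mayer--Vietoris spectral sequence and exactness of directed colimits, $X_n^1(A)$ is of type $\FP_k$. As $k<n/2$, Theorem~\ref{thm:free} shows that
\[ H^q(X_n(A);M)\rar H^q(X^1_n(A);M) \]
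is injective for all $q\le k$ and all $M$. So $X_n(A)$ is of type $\FP_k$.

In general, let $\Lambda_\bullet\to R$ be as in Definition~\ref{def:finitetype}. For each partial order $\tau$, the map of simplicial groups $T^\tau(\Lambda_\bullet)\to T^\tau(R)$ is a weak equivalence, because on underlying simplicial sets it is a finite power of $\Lambda_\bullet\to R$. It therefore induces a weak equivalence on classifying spaces. By \eqref{equ:cover} and the gluing lemma, $|X_n(\Lambda_\bullet)|\to X_n(R)$ is a weak equivalence. This gives a first quadrant spectral sequence
\[ E_1^{pq}=H^q(X_n(\Lambda_p);M)\ \Longrightarrow\ H^{p+q}(X_n(R);M), \]
natural in the local system $M$. For a directed system $(M_\alpha)$ with colimit zero, the colimit of $E_1^{pq}$ vanishes for $q\le k$ by the free case. So the colimit of the abutment vanishes in degrees at most $k$.
\end{proof}

\begin{thm}\label{thm:elementary}
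Let $R$ be a ring of finite type, let $k\ge1$, and let $n\ge\max(2k+1,k+\sr(R))$. If $K_i(R)$ is finitely generated for $2\le i\le k$, then $\E_n(R)$ is of type $\F_k$.
\end{thm}

\begin{proof}
Write $G=\E_n(R)$, and let $V$ be the identity component of $V_n(R)$. There is a homotopy fiber sequence
\[ V\rar X_n(R)\rar BG. \]
By Theorem~\ref{thm:suslin}(1), $\pi_qV$ is a finitely generated abelian group for $1\le q\le k-1$. It follows that $H_q(V;\Z)$ is finitely generated for $q\le k-1$. This is clear for $k=1$. For $k\ge2$ it holds for the universal cover of $V$ by Serre's theorem, and then for $V$ because $\pi_1V$ is of type $\FP_\infty$.

We show by induction on $j\le k$ that $G$ is of type $\FP_j$, the case $j=0$ being trivial. Let $(M_\alpha)$ be a directed system of $G$--modules with colimit zero. Take the colimit of the Serre spectral sequences:
\[ E_2^{pq}=\colim_\alpha H^p\big(G;H^q(V;M_\alpha)\big)\ \Longrightarrow\ \colim_\alpha H^{p+q}(X_n(R);M_\alpha). \]
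For $q\le k-1$, the $G$--modules $H^q(V;M_\alpha)$ have colimit zero by the universal coefficient theorem. As $G$ is of type $\FP_{j-1}$, we get $E_2^{pq}=0$ for $p\le j-1$ and $q\le k-1$. The differentials arriving at $E^{j,0}$ come from $E_r^{j-r,r-1}$ with $2\le r\le j$, so they all vanish. Hence $E_2^{j,0}=\colim_\alpha H^j(G;M_\alpha)$ injects into the abutment, which is zero by Theorem~\ref{thm:D}. So $G$ is of type $\FP_j$.

For $k=1$ we are done, as types $\FP_1$ and $\F_1$ agree. For $k\ge2$, Theorem~\ref{thm:steinberg} exhibits $G$ as the quotient of a finitely presented group by the finitely generated group $K_2(R)$. So $G$ is finitely presented, and a finitely presented group of type $\FP_k$ is of type $\F_k$ \cite{Wall}.
\end{proof}

\begin{proof}[Proof of Theorem A$'$]
The implication (1)$\Rightarrow$(2) holds for all groups. If (2) holds, then $H_i(\GL_n(R);\Z)$ is finitely generated for $i\le k$. By Theorem~\ref{thm:suslin}(2), so is $H_i(B\GL(R)^+;\Z)$. As $B\GL(R)^+$ is a connected $H$--space, its homotopy groups in degrees at most $k$ are then finitely generated, which is (3).

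Suppose that (3) holds, and let $\E_n(R)\le G\le\GL_n(R)$. By Theorem~\ref{thm:suslin}(1), $G/\E_n(R)$ is a subgroup of $K_1(R)$, so it is finitely generated abelian. The group $\E_n(R)$ is of type $\F_k$ by Theorem~\ref{thm:elementary}. Type $\F_k$ is preserved by extensions, so $G$ is of type $\F_k$.
\end{proof}

Together with Proposition~\ref{prop:resolution}, this also proves Theorem~\ref{thm:A}.

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The rings in question are of finite type by Proposition~\ref{prop:resolution}. They have stable rank at most $d+2$, by \cite{Bass64} in case (1) and by \cite[Thm~7.3]{CS} in case (2). The groups $K_i(\mathcal O)$ are finitely generated for all $i\ge0$, by \cite{Q72,Q73b} and the localization sequence \cite{Q73a}. For a regular noetherian ring $\Lambda$, one has $K_i(\Lambda[t])\cong K_i(\Lambda)$ \cite{Q73a}, and for each automorphism $\theta$ of $\Lambda$ an exact sequence
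\[ K_i(\Lambda)\rar K_i(\Lambda_\theta[t^{\pm1}])\rar K_{i-1}(\Lambda), \]
where $K_{-1}(\Lambda)=0$ \cite{Q73a,Wald}. Our rings are built from $\mathcal O$ or $\Z$ by these two operations, which preserve being regular noetherian. So all of their $K$--groups are finitely generated, and Theorem~A$'$ applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
For fixed $k$ and large $n$, Theorem~\ref{thm:A} says that $\phi(\GL_n(R))\ge k$ if and only if $\kappa(R)\ge k$. This gives (1). The lower bound in (2) is Corollary~\ref{cor:B} with $k=\lfloor(n-1)/2\rfloor$, for which $k+d+2\le n$ when $n\ge 2d+2$. For the upper bound, type $\FP_{n-1}$ passes to retracts, and the retract $\SL_n(\Z[t])$ is not of type $\FP_{n-1}$ \cite{BMW}.
\end{proof}

\appendix

\section{Acyclicity of pairs}\label{app:pairs}

We record here how the number $\nu$ of Definition~\ref{def:FP} behaves under unions and group extensions. Both lemmas are standard.

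\begin{lem}\label{lem:MV}
Let $(Z,Z')$ be a pair of simplicial sets, with $Z$ the union of a finite family of subcomplexes. Suppose that $\nu(W,W\cap Z')\ge e-p$ whenever $W$ is the intersection of $p+1$ members of the family. Then $\nu(Z,Z')\ge e$.
\end{lem}

\begin{proof}
The Mayer--Vietoris spectral sequence converges to $H_{p+q}(Z,Z';M)$. Its term $E^1_{pq}$ is the sum of the groups $H_q(W,W\cap Z';M)$ over such intersections, so it vanishes for $p+q<e$.
\end{proof}

Let $G=U\rtimes Q$, and let $F=\bigcup_\alpha BU_\alpha$ for a family of $Q$--invariant subgroups $U_\alpha\le U$. We write
\[ F\rtimes Q=\bigcup_\alpha B(U_\alpha\rtimes Q)\subset BG, \]
and $p\colon F\rtimes Q\to BQ$ for the projection. A simplex $(u_1q_1,\dots,u_rq_r)$ lies in $F\rtimes Q$ exactly when $(u_1,\dots,u_r)$ lies in $F$. We use the same notation for pairs.

\begin{lem}\label{lem:bundle}
Let $1\to U\to G\to Q\to1$ be an extension of groups.

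\noindent
(1) Let $Z'\subset Z\subset BQ$ be subcomplexes with $\nu(Z,Z')\ge e$, and let $\widetilde Z'\subset\widetilde Z$ be their preimages in $BG$. Then $\nu(\widetilde Z,\widetilde Z')\ge e$. Moreover, for every section $\sigma\colon Z\to\widetilde Z$ and every local system $M$ on $\widetilde Z$, the map
\[ \sigma_*\colon H_e(Z,Z';\sigma^*M)\rar H_e(\widetilde Z,\widetilde Z';M) \]
is surjective.

\noindent
(2) Suppose that $G=U\rtimes Q$, and that $F'\subset F\subset BU$ are unions of nerves of $Q$--invariant subgroups. For every subcomplex $Z'\subset BQ$, possibly empty,
\[ \nu\big(F\rtimes Q,\ (F'\rtimes Q)\cup p^{-1}Z'\big)\ \ge\ \nu(BQ,Z')+\nu(F,F'). \]
\end{lem}

\begin{proof}
In (1), the map $\widetilde Z\to Z$ is a fibration with fiber $BU$. The Serre spectral sequence has
\[ E^2_{ab}=H_a(Z,Z';H_b(U;M)), \]
which vanishes for $a<e$. This gives the first claim, and an isomorphism $H_e(\widetilde Z,\widetilde Z';M)\cong H_e(Z,Z';M_U)$, where $M_U$ is the local system of coinvariants. Under this isomorphism, $\sigma_*$ is induced by the surjection of local systems $\sigma^*M\to M_U$. It is onto because $H_{e-1}(Z,Z';-)$ vanishes on the kernel.

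In (2), the pull-back of $(F\rtimes Q,F'\rtimes Q)$ along any $r$--simplex of $BQ$ is isomorphic to $\Delta^r\times(F,F')$. So this is a pair of fiber bundles over $BQ$, and the claim follows from the relative Serre spectral sequence, with $E^2_{ab}=H_a(BQ,Z';H_b(F,F';M))$.
\end{proof}

\section{Resolutions of noetherian rings}\label{app:resolution}

The following result supplies our examples of rings of finite type. It is an associative version of a familiar fact about resolutions of commutative noetherian rings, and is presumably known to experts.

\begin{prop}\label{prop:resolution}
Let $R$ be a finitely presented ring such that $R$ and $R\otimes_\Z R^{op}$ are left and right noetherian. Then $R$ is of finite type. In particular, this holds for finitely generated commutative rings, and for $\Z\pi$ with $\pi$ virtually polycyclic.
\end{prop}

\begin{proof}
We build simplicial rings $\Lambda^{(1)}\subset\Lambda^{(2)}\subset\cdots$ over $R$, each free on finitely many generators in every degree. They will satisfy $\pi_0\Lambda^{(j)}=R$ and $\pi_i\Lambda^{(j)}=0$ for $0<i<j$, and $\Lambda^{(j+1)}$ will agree with $\Lambda^{(j)}$ in degrees at most $j$. Their union is then the required resolution.

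For $\Lambda^{(1)}$, take the generators of a finite presentation in degree $0$. For each relator $r$, freely adjoin a generator $y$ of degree $1$ with $d_0y=r$ and $d_1y=0$, together with its degeneracies. Given $\Lambda=\Lambda^{(j)}$, suppose that $\pi_j\Lambda$ is finitely generated as an $R$--bimodule. Represent each generator by a normalized cycle $z$, and freely adjoin a generator $y$ of degree $j+1$ with $d_0y=z$ and all other faces zero, together with its degeneracies. The resulting ring $\Lambda^{(j+1)}$ has the same homotopy groups below degree $j$. Its $\pi_j$ is a quotient bimodule of $\pi_j\Lambda$ in which the generators vanish, so it is zero. It remains to prove that $\pi_j\Lambda$ is finitely generated.

The kernel $\mathfrak a$ of $\Lambda\to R$ is $(j-1)$--connected, with $\pi_j\mathfrak a=\pi_j\Lambda$. The cofiber sequence $\mathfrak a\Lot_\Lambda R\to R\to R\Lot_\Lambda R$ gives isomorphisms of bimodules
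\[ \pi_{j+1}(R\Lot_\Lambda R)\ \cong\ \pi_j(\mathfrak a\Lot_\Lambda R)\ \cong\ \pi_j\Lambda. \]
Filtering by simplicial degree gives a first quadrant spectral sequence of bimodules
\[ E^1_{pq}=\Tor_q^{\Lambda_p}(R,R)\ \Longrightarrow\ \pi_{p+q}(R\Lot_\Lambda R). \]
As $R\otimes R^{op}$ is noetherian, it is enough to show that $\Tor^A_q(R,R)$ is a finitely generated bimodule when $A$ is a free ring on $d<\infty$ generators mapping to $R$. The standard exact sequence of $A$--bimodules $0\to(A\otimes A)^d\to A\otimes A\to A\to0$ yields a cofiber sequence
\[ (R\Lot_\Z R)^d\rar R\Lot_\Z R\rar R\Lot_AR. \]
So we only need $R\otimes R$ and $\Tor_1^\Z(R,R)$ to be finitely generated, and the first is cyclic.

For the second, let $\mathfrak t\subset R$ be the ideal of additive torsion. As $R/\mathfrak t$ is flat over $\Z$, we have $\Tor_1^\Z(R,R)\cong\Tor_1^\Z(\mathfrak t,\mathfrak t)$. Since $R$ is noetherian, $\mathfrak t$ has bounded exponent. It thus has a finite filtration by two-sided ideals with each quotient killed by a prime. For two such quotients $M$ and $M'$, there is a natural isomorphism $\Tor_1^\Z(M,M')\cong M\otimes M'$. This bimodule is finitely generated, because $M$ is a finitely generated left module and $M'$ a finitely generated right module.

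The two classes of examples satisfy the hypotheses by Hilbert's basis theorem, and by Hall's theorem \cite{Hall} that integral group rings of virtually polycyclic groups are noetherian, applied to $\pi$ and $\pi\times\pi$.
\end{proof}

\end{document}
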